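\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}

\title[Absolute continuity of the integrated density of states]{Absolute continuity of the integrated density of states for arbitrary frequency vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For analytic quasi-periodic Schr\"odinger operators on $\ell^2(\Z)$, the density of states measure is absolutely continuous on the set where the Lyapunov exponent is positive. This holds for any number of rationally independent frequencies, with no arithmetic condition, no largeness of the coupling and no genericity of the potential.
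\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq1$ and let $v:\T^d\to\R$ be analytic. This paper is about the operators
\begin{equation}
(H_\theta\phi)_n=\phi_{n+1}+\phi_{n-1}+v(\theta+n\omega)\phi_n,\qquad \theta\in\T^d,
\end{equation}
on $\ell^2(\Z)$. The frequency vector $\omega$ is only assumed to be \emph{rationally independent}: $k\cdot\omega\notin\Z$ for all $k\in\Z^d\setminus\{0\}$. If $\mu_\theta$ is the spectral measure of $H_\theta$ and $\delta_0$, then $\nu=\int\mu_\theta\dd\theta$ is the density of states measure, and $\mathcal N(E)=\nu((-\infty,E])$ is the integrated density of states (IDS). By the Thouless formula, the logarithmic potential of $\nu$ is the Lyapunov exponent:
\begin{equation}\label{eq:Thouless}
L(z)=\int\log|z-E|\dd\nu(E)\geq0 .
\end{equation}

Craig and Simon \cite{CS} deduced from \eqref{eq:Thouless} that $\mathcal N$ is log-H\"older continuous. Better moduli of continuity depend on the arithmetic of $\omega$. For Diophantine $\omega$ and $L>0$, Goldstein and Schlag \cite{GS1} obtained H\"older continuity when $d=1$ and a weaker modulus when $d\geq2$. The one-frequency result was extended to some Liouville frequencies in \cite{YZ,HZ}. Han and Schlag \cite{HS}, whose work is our starting point, reached the explicit range $L>4\kappa\beta(\omega)$. Here $\kappa$ is Avila's acceleration \cite{Global} and $\beta(\omega)$ is the exponential rate of rational approximation of $\omega$. Some restriction is necessary: by Avila, Last, Shamis and Zhou \cite{ALSZ}, H\"older continuity fails for the almost Mathieu operator with $L>0$ if $\omega$ is sufficiently Liouville.

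Absolute continuity of $\mathcal N$, on the other hand, has no known arithmetic obstruction. For $d=1$ it has been established in the following cases.
\begin{itemize}
\item Where $L>0$, for almost every frequency, by Goldstein and Schlag \cite{GS2}.
\item For the non-critical almost Mathieu operator and all irrational frequencies, by Avila and Damanik \cite{AD}. Ge, Jitomirskaya and Zhao \cite{GJZ} treated its perturbations under an arithmetic condition. Ge and Jitomirskaya \cite{GJ} treated all irrational frequencies for non-critical operators of type I, which in the regime $L>0$ means $\kappa=1$.
\item For Diophantine frequencies and large coupling, by Wang, Xu, You and Zhou \cite{WXYZ} for trigonometric polynomials, and by Li, Wang, You and Zhou \cite{LWYZ} for analytic potentials. The latter work answers a question of Eliasson. It also covers higher-dimensional lattices with a one-dimensional phase.
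\end{itemize}
For $d\geq2$ much less is available. Bourgain \cite{Bo} proved continuity of $L$, and positivity at large coupling, for all frequency vectors. See \cite{Po} for moduli of continuity, and \cite{GSV} for the structure of the spectrum at large coupling. We know of no earlier absolute continuity theorem for general analytic $v$ on $\T^d$, $d\geq 2$, in the regime $L>0$, even for almost every $\omega$ and large coupling.

Our main result settles the question in this regime.

\begin{theorem}\label{thm:main}
Let $d\geq1$, let $v:\T^d\to\R$ be analytic, and let $\omega$ be rationally independent. Then the restriction of $\nu$ to $\{E\in\R: L(E)>0\}$ is absolutely continuous.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $v$ and $\omega$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item If $v$ is non-constant, there is $g_0(v)$, independent of $\omega$, such that the IDS for the potential $gv$ is absolutely continuous on $\R$ whenever $g>g_0(v)$.
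\item If $E$ lies in the spectrum and $L(E)>0$, then every neighborhood of $E$ meets the spectrum in a set of positive Lebesgue measure.
\item If $d=1$, the singular part of $\nu$ is exactly the restriction of $\nu$ to the critical energies, that is, to those with $L=0$ and $\kappa>0$.
\end{enumerate}
\end{corollary}

\begin{remark}
The condition $L>0$ cannot be dropped, as the critical almost Mathieu operator shows \cite{AD}. The theorem fails for general almost periodic potentials \cite{Alp}. By \cite{ALSZ}, the density need not belong to $L^p$ for any $p>1$.
\end{remark}

As in \cite{GS2}, absolute continuity will come from a lower bound on the slopes, with respect to the phase, of finite volume eigenvalues. In \cite{GS2} and in the recent work \cite{HSY}, small slopes are excluded by Sard's theorem together with H\"older continuity of $\mathcal N$. That route is closed for general $\omega$. We use neither large deviation estimates nor the Avalanche Principle, and we make no use of localization, which can fail.

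The proof has two parts. First, $L(E)>0$ forces the eigenvalues of every large box to form an exponentially narrow cluster around a typical spectral energy $E$. A count of crossings shows that the eigenvalues in a cluster have nearly the same slope. The slope is therefore handed on from scale to scale, with errors governed by the widths of the clusters. Second, we show that at an initial scale the slope is typically much larger than all these widths. This is Theorem \ref{thm:flat}. It rests on an energy estimate for plurisubharmonic functions restricted to the complex spectral curve.

The crossing count adapts the use of resultants and Jensen's formula in \cite{GS2}. The energy estimate is a variant of the inequalities of Chern--Levine--Nirenberg \cite{CLN} and Bedford--Taylor \cite{BT}.

Our notation is as follows. We use the maximum norm $|\cdot|$ on $\R^d$ and $\C^d$, and $\|\theta\|=\mathrm{dist}(\theta,\Z^d)$. We fix $\varepsilon_0>0$ such that $v$ is holomorphic and bounded for $|\mathrm{Im}\,\theta|<8\varepsilon_0$. Constants $C,c>0$ depend only on $v$, $d$ and $\varepsilon_0$. We abbreviate plurisubharmonic to psh, and set
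\[
I_s(E)=[E-e^{-s},E+e^{-s}].
\]
Sums over $s$ run over integers.

Sec.~2 collects the finite volume tools. In Sec.~3 we state Theorem \ref{thm:flat} and derive Theorem \ref{thm:main} from it. Sec.~4 contains the energy estimate, and Theorem \ref{thm:flat} is proved in Sec.~5.

\section{Preliminaries}

\subsection{Cocycles and Lyapunov exponents}
Let
\[
M_n(\theta,z)=\prod_{x=n}^{1}\begin{pmatrix}z-v(\theta+x\omega)&-1\\1&0\end{pmatrix}.
\]
Subadditivity and unique ergodicity \cite{Fu} give, for each fixed $z$,
\begin{equation}\label{eq:LE}
L(z)=\inf_n\frac1n\int_{\T^d}\log\|M_n(\theta,z)\|\dd\theta=\lim_{n\to\infty}\ \sup_{\theta\in\T^d}\frac1n\log\|M_n(\theta,z)\|.
\end{equation}

\subsection{Finite volume operators}
A \emph{box} is a finite interval $\Lambda\subset\Z$ with at least two sites. For $a\in[0,1]^2$, let $H^a_\Lambda(\theta)$ be the Dirichlet restriction of $H_\theta$ to $\Lambda$, with $a_1$ and $a_2$ added to the potential at the two endpoints. For real $\theta$ its eigenvalues $\lambda^a_{\Lambda,j}(\theta)$ are simple, hence analytic. We call $\nabla\lambda^a_{\Lambda,j}$ the \emph{slope}.

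Let $\nu^a_{\Lambda,\theta}$ be the normalized eigenvalue counting measure. For complex $\theta$ it is a probability measure on a fixed disk. Unique ergodicity, applied to the moments, shows that
\begin{equation}\label{eq:weak}
\nu^a_{\Lambda,\theta}\to\nu\quad\text{weakly as }|\Lambda|\to\infty,\text{ uniformly in $a$ and $\theta\in\T^d$.}
\end{equation}

Fix $\theta\in\T^d$ and an interval $J\subset\R$. Write $\#_\Lambda$ for the number of eigenvalues of the box $\Lambda$ in $J$, where each box may have its own $a$. Decoupling a box and changing its boundary condition is a perturbation of rank at most $4$. So for disjoint boxes $\Lambda_i\subset\Lambda$,
\begin{equation}\label{eq:rank}
\#_\Lambda\geq\sum_i(\#_{\Lambda_i}-4),\qquad\text{and}\qquad \#_\Lambda\leq\sum_i(\#_{\Lambda_i}+4)\ \text{ if }\bigcup_i\Lambda_i=\Lambda .
\end{equation}

We average over the boundary condition, and put
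\[
\bar\nu_{n,\theta}=\int\nu^a_{[1,n],\theta}\dd a,\qquad
u_n(\theta,z)=\int\log|z-\lambda|\dd\bar\nu_{n,\theta}(\lambda)=\frac1n\int\log|\det(z-H^a_{[1,n]}(\theta))|\dd a .
\]
The determinant equals $c_0+c_1a_1+c_2a_2+c_3a_1a_2$, where the $c_i$ are, up to sign, the entries of $M_n(\theta,z)$. The integral in $a$ of the logarithm of its modulus is a continuous function of $(c_i)\in\C^4\setminus\{0\}$, hence bounded on the unit sphere. Therefore $u_n$ is continuous and psh in $(\theta,z)$, and
\begin{equation}\label{eq:un}
\Big|u_n-\frac1n\log\|M_n\|\Big|\leq\frac Cn,\qquad |u_n(\theta,z)-\log(1+|z|)|\leq C .
\end{equation}
The second bound uses $\|M_n\|\geq1$ for bounded $z$, and the support of $\bar\nu_{n,\theta}$ for large $z$.

Let $\PP_n$ be the uniform probability measure on the triples $(\theta,a,j)\in\T^d\times[0,1]^2\times\{1,\dots,n\}$, and let $\EE_n$ be its expectation. Under $\EE_n$ we write $\lambda=\lambda^a_{[1,n],j}(\theta)$. Given $\theta$, the law of $\lambda$ is $\bar\nu_{n,\theta}$.

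\subsection{Counting crossings}

\begin{lemma}\label{lem:cross}
For every Borel set $U\subset\R$,
\begin{equation}\label{eq:flux}
\EE_n\big[|\nabla\lambda|\,\one_U(\lambda)\big]\leq C\,\mathrm{mes}(U).
\end{equation}
Next, let $\lambda_j(\theta)=\lambda^a_{\Lambda,j}(\theta)$ and $\tilde\lambda_i(\theta)=\lambda^{a'}_{\Lambda',i}(\theta+t)$, with arbitrary $\Lambda,\Lambda',a,a'$ and $t\in\T^d$. For $0<\eta\leq1/2$,
\begin{equation}\label{eq:cross}
\frac1{|\Lambda||\Lambda'|}\sum_{j,i}\int_{\T^d}|\nabla\lambda_j-\nabla\tilde\lambda_i|\,\one_{\{|\lambda_j-\tilde\lambda_i|\leq\eta\}}\dd\theta\leq C\eta\log\frac1\eta .
\end{equation}
\end{lemma}

\begin{proof}
It is enough to treat one partial derivative. Freeze the other coordinates and call the remaining one $\zeta$. We use the area formula
\[
\int_\T|f'|\one_U(f)\dd\zeta=\int_U\#\{\zeta\in\T:f(\zeta)=y\}\dd y .
\]
We also use the following consequence of Jensen's formula: if $P$ is $1$-periodic, holomorphic and bounded by $M$ for $|\mathrm{Im}\,\zeta|<\varepsilon_0$, then it has at most $C\log(M/|P(0)|)$ zeros on $\T$, counted with multiplicity.

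Take $P=\det(y-H^a_{[1,n]})$ with $|y|\leq C$. By \eqref{eq:un}, the average over $a$ of its number of real zeros is at most $Cn$. This gives \eqref{eq:flux}.

For \eqref{eq:cross}, let $N=|\Lambda||\Lambda'|$ and take
\[
P_y=\prod_{j,i}(\lambda_j-\tilde\lambda_i-y)=\det\big(H^a_\Lambda(\theta)\otimes1-1\otimes H^{a'}_{\Lambda'}(\theta+t)-y\big).
\]
This function is holomorphic and bounded by $C^N$. Integrating factor by factor, we get $\frac1{2\eta}\int_{-\eta}^\eta\log|P_y(0)|\dd y\geq N(\log\eta-1)$. So the average over $|y|\leq\eta$ of the number of real zeros of $P_y$ is at most $CN\log(1/\eta)$.
\end{proof}

\subsection{Clusters of eigenvalues}
Positivity of $L$ enters only through the next lemma.

\begin{lemma}\label{lem:cluster}
For every $\theta$, for $\mu_\theta$-a.e.\ $E$, and for every integer $S_0\geq1$,
\[
\liminf_{n\to\infty}\ \inf_{\Lambda,a}\ \sum_{s=S_0}^n\nu^a_{\Lambda,\theta}(I_s(E))\geq\min(1,L(E)/4),
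\]
where $\Lambda$ ranges over the boxes $[1,n]-x$ with $n/4<x\leq n/2$.
\end{lemma}

\begin{proof}
By Shnol's theorem, for $\mu_\theta$-a.e.\ $E$ the equation $H_\theta\phi=E\phi$ has a nonzero solution with $|\phi_x|\leq1+|x|$. Choose $y\in\{0,1\}$ with $\phi_y\neq0$. The vector $(H^a_\Lambda-E)(\phi|_\Lambda)$ is supported at the endpoints of $\Lambda$ and has norm $O(n)$. The cofactors linking $y$ to the endpoints are determinants on intervals of length at most $3n/4$. Cramer's rule and \eqref{eq:LE} therefore give
\[
\frac1n\log|\det(H^a_\Lambda-E)|\leq\frac34L(E)+o(1).
\]
On the other hand, \eqref{eq:weak} and \eqref{eq:Thouless} give $\int\log\max(|\lambda-E|,e^{-S_0})\dd\nu^a_{\Lambda,\theta}(\lambda)\geq L(E)-o(1)$. Subtracting,
\[
\frac14L(E)-o(1)\leq\int\log^+\frac{e^{-S_0}}{|\lambda-E|}\dd\nu^a_{\Lambda,\theta}(\lambda)\leq\sum_{s\geq S_0}\nu^a_{\Lambda,\theta}(I_s(E)).
\]
If all terms with $s>n$ vanish, we are done. Otherwise each term with $s\leq n$ is at least $1/n$.
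\end{proof}

\subsection{Matching energies with eigenvalues}

\begin{lemma}\label{lem:match}
Fix $n$, $a$ and $\theta\in\T^d$. Put $\lambda_j=\lambda^a_{[1,n],j}(\theta)$, $\sigma=\nu^a_{[1,n],\theta}$ and $\bar\mu=\frac1n\sum_{x=1}^n\mu_{\theta+x\omega}$. There are probability vectors $(\pi(E,j))_{j=1}^n$, measurable in $(\theta,a,E)$, such that $\int\pi(E,j)\dd\bar\mu(E)\leq C/n$ for each $j$, and
\begin{equation}\label{eq:match}
\pi(E,j)>0\quad\Longrightarrow\quad|\lambda_j-E|\cdot\sigma([E-\eta,E+\eta])\leq\eta\ \text{ for all }\eta>0 .
\end{equation}
\end{lemma}

\begin{proof}
If $E=\lambda_j$, set $\pi(E,j)=1$. This contributes at most $1/n$, since eigenvalues of $H_\theta$ are simple. For any other $E$, let $\eta(E)$ be the smallest maximizer of $\sigma([E-\eta,E+\eta])/\eta$. Put $J(E)=[E-\eta(E),E+\eta(E)]$ and $T(E)=\{j:\lambda_j\in J(E)\}\neq\emptyset$. Every $j\in T(E)$ satisfies the inequality in \eqref{eq:match}.

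As in \cite{GS2,HS}, we bound spectral mass by a trace of the Green's function. Let $\eta=\eta(E)$. The resolvents at $E+i\eta$ of $H_\theta$ and of $H^a_{[1,n]}\oplus H_\theta|_{\Z\setminus[1,n]}$ differ by an operator of rank at most $4$ and norm at most $2/\eta$. Taking traces over $[1,n]$,
\[
\bar\mu(J(E))\leq\int\frac{2\eta^2\dd\bar\mu(\lambda)}{(\lambda-E)^2+\eta^2}\leq\int\frac{2\eta^2\dd\sigma(\lambda)}{(\lambda-E)^2+\eta^2}+\frac{16}n\leq C\sigma(J(E)).
\]
The last step uses $\sigma([E-2^i\eta,E+2^i\eta])\leq2^i\sigma(J(E))$ and $\sigma(J(E))\geq1/n$.

Let $T\subset\{1,\dots,n\}$. By Besicovitch's theorem, the set $\{E\in\mathrm{supp}\,\bar\mu:T(E)\subset T\}$ is covered with bounded overlap by intervals $J(E)$ centered in it. Its $\bar\mu$-measure is thus at most $C|T|/n$. This is Hall's condition. By the max-flow min-cut theorem, the mass of each of the finitely many sets $\{E:T(E)=T\}$ can be distributed over $T$ so that no index receives more than $C/n$ in total. This defines $\pi$; on sets of mass zero we take it uniform on $T(E)$. Choosing the lexicographically smallest admissible distribution makes $\pi$ measurable.
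\end{proof}

\subsection{Returns of the shift}
For Liouville $\omega$, a cluster of width $e^{-s}$ may persist through a huge number of scales. The following lemma groups all scales into $O(s^2)$ ranges.

\begin{lemma}\label{lem:returns}
There are sets $\cK_1\subset\cK_2\subset\cdots$ of non-negative integers, with $|\cK_s|\leq Cs^2$, that have the following property. Suppose that $0\leq k\leq l\leq k'$, that $k'\geq k+2$, and that $\cK_s\cap(k,k')=\emptyset$. Suppose that $0\in\Lambda$, $|\Lambda|=2^l$ and $\nu^a_{\Lambda,\theta}(I_s(E))\geq s^{-2}$. Then for every box $\Lambda'\supset[-2^{k'+1},2^{k'+1}]$, the matrix $H^a_{\Lambda'}(\theta)$ has at least $2^{k'-3}s^{-2}$ eigenvalues within distance $Ce^{-s}$ of $E$.
\end{lemma}

\begin{proof}
Call $x\in\Z$ a \emph{return} if $\|x\omega\|\leq e^{-s}$. Let $2^k\rho_s(k)$ be the largest number of returns among $2^k$ consecutive integers. Then $\rho_s(k)$ is non-increasing in $k$, and $e^{-ds}\leq\rho_s(k)\leq1$ by equidistribution.

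Put into $\cK_s$ all $k$ with $2^k\leq16s^2$. Also put in $k$ and $k+1$ whenever $\lfloor\log_2\rho_{s'}(k)\rfloor\neq\lfloor\log_2\rho_{s'}(k+1)\rfloor$ for some integer $1\leq s'\leq s$. Then $|\cK_s|\leq Cs^2$.

The hypotheses imply $2^l>8s^2$ and $\rho_s(k')\geq\rho_s(l)/2$. Cut a window of length $2^{k'}$ with the largest number of returns into windows of length $2^l$. At least half of these contain a return. Using every second one of those, we find $R\geq2^{k'-l-2}$ returns $y_1<\dots<y_R<y_1+2^{k'}$ with gaps larger than $2^l$.

The boxes $\Lambda+y_i-y_1\subset\Lambda'$ are disjoint, and the potential on each differs from that on $\Lambda$ by at most $Ce^{-s}$. By \eqref{eq:rank}, $\Lambda'$ has at least $R(2^ls^{-2}-4)\geq2^{k'-3}s^{-2}$ eigenvalues within $Ce^{-s}$ of $E$.
\end{proof}

\section{Absolute continuity of IDS}

The size of a cluster of width $e^{-s}$, at all scales from $n$ upward, is controlled by the maximal function
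\[
m^*_{n,s}(\theta,E)=\sup_{R\geq0}\frac1{2R+1}\sum_{|i|\leq R}\bar\nu_{n,\theta+in\omega}\big([E-2e^{-s},E+2e^{-s}]\big).
\]
Our main technical result says that, around a typical eigenvalue, the clusters that are wider than its slope are negligible.

\begin{theorem}\label{thm:flat}
We have
\[
\lim_{S_0\to\infty}\ \limsup_{n\to\infty}\ \EE_n\sum_{s\geq S_0}\one_{\{|\nabla\lambda|\leq e^{-s}\}}\,m^*_{n,s}(\theta,\lambda)=0 .
\]
\end{theorem}

The proof occupies Sec.~4 and 5. To apply it, we place all scales on one probability space $(\PP,\EE)$.

Choose $\theta\in\T^d$ uniformly and then $E$ according to $\mu_\theta$, so that $E$ has law $\nu$. Independently, choose $a\in[0,1]^2$ and integers $x_k\in(2^{k-2},2^{k-1}]$, $k\geq2$, all uniform and independent. Put
\[
\Lambda_k=[1,2^k]-x_k,\qquad\theta_k=\theta-x_k\omega,\qquad b_k(s)=\nu^a_{\Lambda_k,\theta}(I_s(E)).
\]
Thus $0\in\Lambda_k$ and $H^a_{\Lambda_k}(\theta)=H^a_{[1,2^k]}(\theta_k)$. Finally, choose $j_k$ according to the vector $\pi(E,\cdot)$ that Lemma \ref{lem:match} provides for $(2^k,a,\theta_k)$, and put
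\[
E_k=\lambda^a_{\Lambda_k,j_k}(\theta),\qquad\xi_k=\nabla\lambda^a_{\Lambda_k,j_k}(\theta).
\]
Given $(\theta_k,a)$, the law of $E$ is at most $4\bar\mu$. Hence Lemma \ref{lem:match} yields
\begin{gather}
\text{the law of }(\theta_k,a,j_k)\text{ is at most }C\,\PP_{2^k},\label{eq:dom}\\
b_k(s)\geq s^{-2}\quad\Longrightarrow\quad|E_k-E|\leq s^2e^{-s}.\label{eq:close}
\end{gather}

\begin{lemma}\label{lem:stable}
For any $2\leq k_0<K$ there is a random variable $\Gamma\geq0$ with $\EE\Gamma\leq C$ and the following property. Suppose that $S\geq C$, and that for each $k\in[k_0,K]$ there is an integer $s(k)>S$ with $b_k(s(k))\geq s(k)^{-2}$. Then
\[
|\xi_K-\xi_{k_0}|\leq e^{-3S/4}\,\Gamma .
\]
\end{lemma}

\begin{proof}
For a box $\Lambda'$, write $\tilde\lambda_p=\lambda^a_{\Lambda',p}(\theta)$ and define
\[
\Gamma_s(i,\Lambda')=\frac1{|\Lambda'|}\sum_p|\xi_i-\nabla\tilde\lambda_p|\,\one_{\{|E_i-\tilde\lambda_p|\leq2s^2e^{-s}\}} .
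\]
Let $\Lambda^*_l$ be the box concentric with $\Lambda_l$ and five times as long. We claim that for $s\geq C$,
\begin{equation}\label{eq:Gamma}
\EE\,\Gamma_s(i,\Lambda')\leq Cs^3e^{-s}\qquad\text{if }\Lambda'\in\{\Lambda_l,\Lambda_l^*\}\text{ and }l\geq i-1 .
\end{equation}
Indeed, $\Gamma_s(i,\Lambda')$ is a function of $(\theta_i,a,j_i)$ and of the relative position $y=x_i-x_l$. If $y$ is replaced by any fixed integer, the bound follows from \eqref{eq:dom} and \eqref{eq:cross}. This covers $l=i$. If $l\neq i$, then $|y|\leq2^l$, and given $(\theta_i,a,j_i,x_i)$ each value of $y$ has probability at most $2^{2-l}$. Summing over $y$ proves \eqref{eq:Gamma}.

An \emph{$s$-interval} is an interval $[k,k']$ between consecutive points of $(\cK_s\cap[k_0,K])\cup\{k_0,K\}$. Its \emph{reference boxes} are $\Lambda_k$ and $\Lambda_{k'}$ if $k'=k+1$, and $\Lambda^*_{k'}$ otherwise. Let $\Gamma_s$ be the sum of $\Gamma_s(k,\Lambda')+\Gamma_s(k',\Lambda')$ over all $s$-intervals and their reference boxes $\Lambda'$. By \eqref{eq:Gamma}, $\EE\Gamma_s\leq Cs^5e^{-s}$.

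Now suppose that the numbers $s(k)$ exist. For an edge $\mathsf e=[k,k+1]\subset[k_0,K]$, let $J_s(\mathsf e)$ be the $s$-interval containing it. These intervals decrease with $s$. Let $s_{\mathsf e}>S$ be the least $s$ such that $s(l)\leq s$ for some $l\in J_s(\mathsf e)$, and put $J(\mathsf e)=J_{s_{\mathsf e}}(\mathsf e)$.

If some $l\in J(\mathsf e)$ had $s(l)<s_{\mathsf e}$, then $l\in J_{s(l)}(\mathsf e)$, contradicting minimality. Thus $\min_{l\in J(\mathsf e)}s(l)=s_{\mathsf e}$. If $\mathsf e'\subset J(\mathsf e)$, then $J_s(\mathsf e')=J_s(\mathsf e)$ for all $s\leq s_{\mathsf e}$, so $s_{\mathsf e'}=s_{\mathsf e}$ and $J(\mathsf e')=J(\mathsf e)$. Hence the intervals $J(\mathsf e)$ tile $[k_0,K]$.

Take a tile $[k,k']=J(\mathsf e)$ and let $s=s_{\mathsf e}$. Since $s(k),s(k')\geq s$, \eqref{eq:close} shows that $E_k$ and $E_{k'}$ lie within $s^2e^{-s}$ of $E$. Moreover, $b_l(s)\geq s^{-2}$ for some $l\in[k,k']$. So one of the reference boxes $\Lambda'$ has at least $cs^{-2}|\Lambda'|$ eigenvalues within $Ce^{-s}\leq s^2e^{-s}$ of $E$. This is immediate if $k'=k+1$, and it is Lemma \ref{lem:returns} otherwise. Comparing $\xi_k$ and $\xi_{k'}$ with the slopes of these eigenvalues, we get
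\[
|\xi_k-\xi_{k'}|\leq Cs^2\big(\Gamma_s(k,\Lambda')+\Gamma_s(k',\Lambda')\big).
\]
Summing over the tiles gives $|\xi_K-\xi_{k_0}|\leq C\sum_{s>S}s^2\Gamma_s$. The lemma follows with $\Gamma=C\sum_{s\geq C}s^2e^{3s/4}\Gamma_s$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:main}}
By inner regularity it suffices to show that $\nu(Z)=0$ for each $\gamma\in(0,1)$ and each compact Lebesgue null set $Z\subset\{L\geq\gamma\}$. Fix $\epsilon>0$ and put $\delta=\gamma^2/2500$. We choose a large integer $S_0>10/\gamma$, and then a large $n=2^{k_0}>2S_0$. Let $K>k_0$ be arbitrary, and consider the conditions
\begin{gather}
\sum_{s=S_0}^{2^k}\nu^{a'}_{\Lambda_k,\theta}(I_s(E))\geq\frac\gamma5\quad\text{for all }k\geq k_0\text{ and }a'\in[0,1]^2,\label{eq:G1}\\
\sum_{s=S_0}^{4S_0}b_k(s)\leq\frac\gamma{10}\quad\text{for all }k\geq k_0,\label{eq:G2}\\
\sum_{s\geq S_0}\one_{\{|\xi_{k_0}|\leq e^{-s}\}}\,m^*_{n,s}(\theta_{k_0},E_{k_0})\leq\delta,\label{eq:G3}\\
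\Gamma\leq e^{S_0-2}.\label{eq:G4}
\end{gather}
We can choose $S_0$ and $k_0$, independently of $K$, so that each condition fails on a part of $\{E\in Z\}$ of probability at most $\epsilon$. For \eqref{eq:G1} this follows from Lemma \ref{lem:cluster}. For \eqref{eq:G2} it follows from \eqref{eq:weak}, because $\sum_{s\geq1}\nu(I_s(E))<\infty$ by \eqref{eq:Thouless}. For \eqref{eq:G3} use Theorem \ref{thm:flat}, \eqref{eq:dom} and Markov's inequality. For \eqref{eq:G4} use $\EE\Gamma\leq C$.

We claim that the four conditions imply
\begin{equation}\label{eq:slope}
|\xi_K|\geq e^{-n-2}.
\end{equation}
Let $s_*$ be the largest integer $s\leq n$ with $\max(|\xi_{k_0}|,|E_{k_0}-E|)\leq e^{-s}$, and put $S=2\max(s_*,2S_0)$. We first show that $s_*<n$ and
\begin{equation}\label{eq:coarse}
\sum_{s=S_0}^Sb_k(s)\leq\frac\gamma{10}\quad\text{for all }k\geq k_0 .
\end{equation}
If $s_*\leq2S_0$, this is \eqref{eq:G2}. Suppose that $s_*>2S_0$, and write $m_s^*=m^*_{n,s}(\theta_{k_0},E_{k_0})$. Then $\sum_{s=S_0}^{s_*}m^*_s\leq\delta$ by \eqref{eq:G3}. For $s\leq s_*$ we have $I_s(E)\subset[E_{k_0}-2e^{-s},E_{k_0}+2e^{-s}]$. Therefore
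\begin{equation}\label{eq:bm}
\bar\nu_{n,\theta_{k_0}}(I_s(E))\leq m_s^*,\qquad b_k(s)\leq3m^*_s+16/n\quad(k\geq k_0).
\end{equation}
For the second inequality, cover $\Lambda_k$ by the boxes $\Lambda_{k_0}+in$, $|i|\leq2^k/n$, apply \eqref{eq:rank}, and average over their boundary conditions.

Average \eqref{eq:G1} for $k=k_0$ over $a'$. Its terms decrease in $s$, so the first inequality in \eqref{eq:bm} gives
\[
\frac{s_*-S_0+1}n\cdot\frac\gamma5\leq\delta .
\]
In particular $s_*<n$. By the second inequality, $\sum_{s=S_0}^{s_*}b_k(s)\leq83\delta/\gamma$. Since $b_k$ is decreasing and $s_*>2S_0$, extending this sum to $2s_*$ at most triples it. This proves \eqref{eq:coarse}.

By \eqref{eq:G1} and \eqref{eq:coarse}, $\sum_{s>S}b_k(s)\geq\gamma/10>\sum_{s>S}s^{-2}$. So for each $k\geq k_0$ there is $s(k)>S$ with $b_k(s(k))\geq s(k)^{-2}$. By \eqref{eq:close},
\[
|E_{k_0}-E|\leq S^2e^{-S}\leq e^{-s_*-1}.
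\]
The maximality of $s_*$ now forces $|\xi_{k_0}|>e^{-s_*-1}\geq e^{-S/2-1}$. On the other hand, Lemma \ref{lem:stable}, \eqref{eq:G4} and $S\geq4S_0$ give $|\xi_K-\xi_{k_0}|\leq e^{-S/2-2}$. As $S\leq2n$, \eqref{eq:slope} follows.

Let $U\supset Z$ be open. From \eqref{eq:slope}, \eqref{eq:dom} and \eqref{eq:flux},
\begin{align*}
\nu(Z)&\leq4\epsilon+\PP(E\in Z,\ E_K\notin U)+\PP(E_K\in U,\ |\xi_K|\geq e^{-n-2})\\
&\leq4\epsilon+\PP(E\in Z,\ E_K\notin U)+Ce^{n}\,\mathrm{mes}(U).
\end{align*}
Lemma \ref{lem:cluster}, applied with arbitrarily large lower limits of summation, and \eqref{eq:close} show that $E_K\to E$ almost surely on $\{E\in Z\}$. Let $K\to\infty$, then $\mathrm{mes}(U)\to0$, and finally $\epsilon\to0$. We obtain $\nu(Z)=0$. \qed

\subsection*{Proof of Corollary \ref{cor:main}}
Bourgain \cite{Bo} proved that $L$ is continuous in $E$. He also proved that for non-constant $v$ and $g>g_0(v)$, the potential $gv$ has $L>0$ for all $E$ and $\omega$. Since the spectrum is the support of $\nu$, (1) and (2) follow.

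Let $d=1$. Energies with $L=\kappa=0$ are almost reducible \cite{A1,A2}, and for almost every $\theta$ the spectral measures are absolutely continuous on the set of these energies \cite[Theorem 3.5 and Sec.~8]{AJM}. With Theorem \ref{thm:main}, this shows that $\nu$ is absolutely continuous off the critical set. By \cite{AFK}, for Lebesgue almost every $E$ with $L(E)=0$ the cocycle is analytically conjugate to rotations, and then $\kappa=0$. So the critical set is Lebesgue null, which gives (3). \qed

\section{Mutual energy of the eigenvalue distributions}

We drop the index $n$ from $u_n$ and $\bar\nu_{n,\theta}$. All constants are independent of $n$. For real $s\geq0$, let $\ell_s$ be the convolution on $\C$ of $\log|z|$ with the Gaussian $\pi^{-1}e^{2s}\exp(-e^{2s}|z|^2)$, and put
\[
w_s(\theta,z)=\int\ell_s(z-\lambda)\dd\bar\nu_\theta(\lambda).
\]
This is the convolution of $u$ in $z$ with the same Gaussian. So $w_s$ is continuous and psh, it decreases to $u$ as $s\to\infty$, and $0\leq w_s-u\leq C$ by \eqref{eq:un}. The radial derivative of $\ell_s$ is $(1-\exp(-e^{2s}|z|^2))/|z|$. A direct computation then gives
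\begin{equation}\label{eq:heat}
q_s(\theta,z):=-\partial_sw_s=2e^{-2s}\partial_z\partial_{\bar z}w_s=\int\exp(-e^{2s}|z-\lambda|^2)\dd\bar\nu_\theta(\lambda)>0 .
\end{equation}
As $q_s$ decreases in $s$ and $\int_0^\infty q_s\dd s\leq C$, a disk of radius $e^{-s}$ has $\bar\nu_\theta$-measure at most $C/(1+s)$. Consequently, for real or complex $\theta$ and $s\geq1$,
\begin{equation}\label{eq:grad}
|\partial_{\bar z}w_s|\leq\int\frac{\dd\bar\nu_\theta(\lambda)}{\max(|z-\lambda|,e^{-s})}\leq\frac{Ce^s}s .
\end{equation}

The object of this section is the mutual energy
\[
\cI_s(t)=\EE_n\big[(w_s-u)(\theta+t,\lambda)\big]\geq0 .
\]
For $|\mathrm{Im}\,t|<\varepsilon_0$ it is a difference of two bounded psh functions of $t$. Fix a smooth, compactly supported probability density $\chi$ on $\R^d$, and write
\[
\langle F\rangle_h=\int_{\R^d}F(hx)\chi(x)\dd x,\qquad h_S=S^{-5d-6}.
\]

\begin{theorem}\label{thm:energy}
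With $S_0$ and $S$ running over the powers of $2$,
\[
\lim_{S_0\to\infty}\ \limsup_{n\to\infty}\ \sum_{S\geq S_0}\langle\cI_S-\cI_{2S}\rangle_{h_S}=0 .
\]
\end{theorem}

\subsection{An estimate on the spectral curve}
Let $\varphi$ be a smooth probability density on $\C^d$ that is positive exactly for $|t|<1$, and let $\varphi_r=r^{-2d}\varphi(\cdot/r)$. Below, $*$ and $\Delta$ denote convolution and the Laplacian in the phase variable, on $\C^d=\R^{2d}$. Note that
\begin{equation}\label{eq:bump}
\varphi_r+r^2|\Delta\varphi_r|\leq C\varphi_{2r}.
\end{equation}
For $0<\rho\leq\varepsilon_0$ define a complex version of $\EE_n$ by
\[
\EE^\rho F=\frac1{(2\rho)^d}\int_{|y|\leq\rho}\int_{\T^d}\int F(x+iy,\lambda)\dd\bar\nu_{x+iy}(\lambda)\dd x\dd y .
\]

\begin{lemma}\label{lem:CLN}
Let $t\in\C^d$ with $|t|\leq\varepsilon_0$, let $0<r\leq2\varepsilon_0$, and let $W_s(\theta,z)=(w_s*\varphi_r)(\theta+t,z)$. For $S\geq1$,
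\[
\EE^\rho\int_S^\infty(-\partial_sW_s)\,\Delta W_s\dd s\leq\frac C{\rho^d}+\frac C{r^2S}.
\]
\end{lemma}

\begin{proof}
Fix $a$ and all complex phase coordinates but one, which we call $\zeta$. Let $\mathcal R$ be the normalization of the curve
\[
\{(\zeta,\lambda):\ \zeta\in\C/\Z,\ |\mathrm{Im}\,\zeta|<3\varepsilon_0,\ \det(\lambda-H^a_{[1,n]}(\theta))=0\},
\]
with components repeated according to multiplicity. It is a proper $n$-sheeted branched cover of the annulus. The pullback $F_s$ of $W_s$ to $\mathcal R$ is smooth, subharmonic and decreasing in $s$, and $|F_s|\leq C_1$ for a constant $C_1$. We claim that
\begin{equation}\label{eq:CLN}
\int_0^\infty\int_{\mathcal R\cap\{|\mathrm{Im}\,\zeta|\leq\varepsilon_0\}}(-\partial_sF_s)\,dd^cF_s\dd s\leq Cn .
\end{equation}

Choose a convex quadratic polynomial $p(\mathrm{Im}\,\zeta)$ with $p<-C_1-1$ for $|\mathrm{Im}\,\zeta|\leq\varepsilon_0$ and $p>C_1+1$ for $|\mathrm{Im}\,\zeta|\geq2\varepsilon_0$. Let $\mathrm M(x,y)$ be smooth, convex, non-decreasing in each variable, and equal to $\max(x,y)$ for $|x-y|\geq1$. Then $\tilde F_s=\mathrm M(F_s,p)$ is smooth, subharmonic, bounded and non-increasing in $s$. It equals $F_s$ over $|\mathrm{Im}\,\zeta|\leq\varepsilon_0$, and $\tilde F_0-\tilde F_s$ is supported in the compact part $\mathcal R'$ of $\mathcal R$ over $|\mathrm{Im}\,\zeta|\leq2\varepsilon_0$. Integration by parts gives
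\[
\frac{\mathrm d}{\mathrm ds}\int_{\mathcal R}(\tilde F_0-\tilde F_s)\,dd^c(\tilde F_0+\tilde F_s)=2\int_{\mathcal R}(-\partial_s\tilde F_s)\,dd^c\tilde F_s ,
\]
and the integrand on the right is non-negative. If $\psi(\mathrm{Im}\,\zeta)\geq0$ is a fixed compactly supported cutoff equal to $1$ on $\mathcal R'$, then
\[
\int_{\mathcal R'}dd^c\tilde F_s\leq\int_{\mathcal R}\tilde F_s\,dd^c\psi\leq Cn .
\]
So the integral that is being differentiated stays between $0$ and $Cn$. This proves \eqref{eq:CLN}.

Write $A=\partial_\zeta\partial_{\bar\zeta}W_s$, $B=\partial_\zeta\partial_{\bar z}W_s$ and $D=\partial_z\partial_{\bar z}W_s>0$. On a sheet $\lambda(\zeta)$, away from the branch points,
\[
\partial_\zeta\partial_{\bar\zeta}F_s=A+2\,\mathrm{Re}(B\overline{\lambda'})+D|\lambda'|^2\geq A-|B|^2/D .
\]
By \eqref{eq:heat}, $-\partial_sW_s=2e^{-2s}D$. By \eqref{eq:grad}, $|B|\leq Ce^s/(rs)$. Hence
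\[
(-\partial_sW_s)A\leq(-\partial_sF_s)\,\partial_\zeta\partial_{\bar\zeta}F_s+\frac C{r^2s^2}.
\]
Integrate over $s\geq S$ and apply $\EE^\rho$. By \eqref{eq:CLN}, the first term on the right contributes at most $C\rho^{-d}$. Summing over the $d$ coordinates finishes the proof.
\end{proof}

\subsection{Changing the averaging scale}

\begin{lemma}\label{lem:scale}
For $S\geq C$ we have $|\langle\cI_S\rangle_{h_S}-\langle\cI_S\rangle_{h_{S/2}}|\leq CS^{-1/8}$.
\end{lemma}

\begin{proof}
Put $\rho=1/S$, $r=h_SS^{-1/8}$, and
\[
Y(t)=\EE^\rho\big[(w_S-u)(\theta+t,\lambda)\big],\qquad t\in\C^d,\quad|t|\leq\varepsilon_0 .
\]
Let $w$ be $w_S$ or $u$. The function $\theta\mapsto\int w(\theta+t,\lambda)\dd\bar\nu_\theta(\lambda)$ is bounded and psh. Indeed, for each $a$ the sum over the eigenvalues is continuous, and it is psh off the zero set of the discriminant. The mean of this function over $\T^d+iy$ is therefore convex and bounded in $y$, hence Lipschitz for $|y|\leq\varepsilon_0$. It follows that
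\begin{equation}\label{eq:Y1}
|Y-\cI_S|\leq C/S .
\end{equation}

Next let $D_s=\Delta(w_s*\varphi_r)\geq0$, and let $D_\infty=\Delta(u*\varphi_r)$ be its limit. By \eqref{eq:bump},
\[
D_s\leq C\Delta(w_s*\varphi_{2r}),\qquad|\partial_sD_s|=|q_s*\Delta\varphi_r|\leq Cr^{-2}q_s*\varphi_{2r}.
\]
Therefore
\[
(D_S-D_\infty)^2\leq|D_S^2-D_\infty^2|\leq Cr^{-2}\int_S^\infty(q_s*\varphi_{2r})\,\Delta(w_s*\varphi_{2r})\dd s .
\]
Evaluate this at $(\theta+t,\lambda)$, and apply Lemma \ref{lem:CLN} and the Cauchy--Schwarz inequality. Since $\rho^{-d}\leq r^{-2}S^{-1}$, we get
\[
|\Delta(Y*\varphi_r)(t)|\leq Cr^{-2}S^{-1/2}\qquad\text{for }|t|\leq\varepsilon_0/2 .
\]
Also $|Y|\leq C$. The interior gradient estimate $|\nabla f|\leq C(R^{-1}\sup|f|+R\sup|\Delta f|)$, on balls of radius $R=rS^{1/4}$, yields
\begin{equation}\label{eq:Y2}
|\nabla(Y*\varphi_r)(t)|\leq Cr^{-1}S^{-1/4}=Ch_S^{-1}S^{-1/8}\qquad\text{for }|t|\leq\varepsilon_0/4 .
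\end{equation}

It remains to remove the convolution. Let $F$ be continuous and psh with $|F|\leq C$, and put $F^h(t)=\langle F(t+\cdot)\rangle_h$, where $t=x+iy$. The derivatives of $F^h$ in $x$ of orders one and two are $O(h^{-1})$ and $O(h^{-2})$. As $F^h$ is subharmonic in each $t_i$, the function $F^h+Cy_i^2/h^2$ is convex in $y_i$. It is also bounded for $|y|\leq2h$. So $F^h$ is $C/h$-Lipschitz for $|t|\leq h$. Applying this to the two psh parts of $\cI_S$, with $h\in\{h_S,h_{S/2}\}$, we find
\begin{equation}\label{eq:Y3}
|\langle\cI_S*\varphi_r\rangle_h-\langle\cI_S\rangle_h|\leq Cr/h\leq CS^{-1/8}.
\end{equation}
By \eqref{eq:Y1}, \eqref{eq:Y2} and \eqref{eq:Y3}, both averages in the lemma equal $(Y*\varphi_r)(0)+O(S^{-1/8})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:energy}}
Summation by parts, $\cI_S\geq0$ and Lemma \ref{lem:scale} give
\begin{equation}\label{eq:tele}
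\sum_{S\geq S_0}\langle\cI_S-\cI_{2S}\rangle_{h_S}\leq\langle\cI_{S_0}\rangle_{h}+CS_0^{-1/8},\qquad h=h_{S_0}.
\end{equation}
Let $\mathcal E(s)=\iint\ell_s(E-E')\dd\nu(E)\dd\nu(E')$. As $s\to\infty$, it decreases to $\mathcal E(\infty)=\int L\dd\nu\geq0$. Fix $S_1>S_0$. By \eqref{eq:weak},
\[
\lim_{n\to\infty}\langle\cI_{S_0}-\cI_{S_1}\rangle_h=\mathcal E(S_0)-\mathcal E(S_1).
\]

Put $\nu_n=\int_{\T^d}\bar\nu_\theta\dd\theta$. Its potential $U_n=\int_{\T^d}u\dd\theta$ satisfies $U_n\geq L-C/n$, by \eqref{eq:LE} and \eqref{eq:un}. We use this twice, together with the symmetry of the logarithmic kernel:
\[
\int U_n\dd\nu_n\geq\int L\dd\nu_n-\frac Cn=\int U_n\dd\nu-\frac Cn\geq\mathcal E(\infty)-\frac{2C}n .
\]
Since $\cI_{S_1}\geq0$,
\[
\langle\cI_{S_1}\rangle_h\leq\frac C{h^d}\int_{\T^d}\cI_{S_1}(t)\dd t=\frac C{h^d}\Big(\iint\ell_{S_1}(E-E')\dd\nu_n(E)\dd\nu_n(E')-\int U_n\dd\nu_n\Big).
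\]
The upper limit of the right side as $n\to\infty$ is at most $Ch^{-d}(\mathcal E(S_1)-\mathcal E(\infty))$. Letting $S_1\to\infty$, we conclude that
\[
\limsup_{n\to\infty}\langle\cI_{S_0}\rangle_h\leq\mathcal E(S_0)-\mathcal E(\infty).
\]
This tends to $0$ as $S_0\to\infty$, and the theorem follows from \eqref{eq:tele}. \qed

\section{Eigenvalues with small slopes}

We now prove Theorem \ref{thm:flat}. Fix an integer $s\geq2$ and put $\eta=e^{-s}$. Fix a smooth function $\psi$ with $\one_{[-3,3]}\leq\psi\leq\one_{[-4,4]}$. For $p\in\Z$, let $Q_p=[p\eta,(p+1)\eta)$ and
\[
f_p(\theta)=\int\psi(\lambda/\eta-p)\dd\bar\nu_\theta(\lambda),\qquad g_p(\theta)=\PP_n\big(\lambda\in Q_p,\ |\nabla\lambda|\leq\eta\ \big|\ \theta\big).
\]
Then $0\leq g_p\leq f_p\leq1$ and $\sum_pf_p\leq9$. For $E\in Q_p$, the function $m^*_{n,s}(\cdot,E)$ is at most the ergodic maximal function of $f_p$ for the shift by $n\omega$. The $L^2$ maximal ergodic theorem therefore gives
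\begin{equation}\label{eq:Ts}
T_s:=\EE_n\big[\one_{\{|\nabla\lambda|\leq\eta\}}\,m^*_{n,s}(\theta,\lambda)\big]\leq C\sum_p\|g_p\|_2\|f_p\|_2 ,
\end{equation}
with norms taken on $\T^d$. Call $p$ \emph{heavy} if $\|f_p\|_1\geq s^{-5d-4}$, and \emph{light} otherwise. There are at most $9s^{5d+4}$ heavy indices.

\begin{lemma}\label{lem:light}
$\sum_{p\ \mathrm{light}}\|g_p\|_2^2\leq Cs^{-4}$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the event that $|\nabla\lambda|\leq\eta$ and $\lambda\in Q_p$ for a light $p$. Put
\[
m(\theta,E)=\int\psi\big(2(\tilde\lambda-E)/\eta\big)\dd\bar\nu_\theta(\tilde\lambda).
\]
For $E\in Q_p$ we have $g_p\leq m(\cdot,E)\leq f_p$. So the sum in the lemma is at most $\EE_n[\one_{\mathcal F}\,m(\theta,\lambda)]$.

For real $t$, write $\tilde\lambda_i=\lambda^{a'}_{[1,n],i}(\theta+t)$. On $\mathcal F$ we have $|\nabla\tilde\lambda_i|\leq|\nabla\tilde\lambda_i-\nabla\lambda|+\eta$, and hence
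\[
|\nabla_t\,m(\theta+t,\lambda)|\leq C+\frac C{n\eta}\int\sum_i|\nabla\tilde\lambda_i-\nabla\lambda|\,\one_{\{|\tilde\lambda_i-\lambda|\leq2\eta\}}\dd a' .
\]
By \eqref{eq:cross}, the expectation of the right side is at most $Cs$, for every $t$. Thus
\[
\EE_n[\one_{\mathcal F}\,m(\theta,\lambda)]\leq\EE_n[\one_{\mathcal F}\,m(\theta+t,\lambda)]+Cs|t| .
\]
Average over $t\in[0,s^{-5}]^d$. If $\lambda\in Q_p$ with $p$ light, the average of $m(\theta+t,\lambda)$ is at most $s^{5d}\|f_p\|_1\leq s^{-4}$. This proves the lemma.
\end{proof}

\begin{lemma}\label{lem:heavy}
For every $t\in\R^d$,
\[
\sum_{p\ \mathrm{heavy}}\|f_p\|_2^2\leq C\big(\cI_s(t)-\cI_{s+1}(t)\big)+Cs^{5d+4}|t| .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:flux}, $\|\nabla f_p\|_1\leq C$. Hence $\|f_p\|_2^2\leq\int f_p(\theta)f_p(\theta+t)\dd\theta+C|t|$. Moreover,
\[
\sum_p\psi(\lambda/\eta-p)\,\psi(\tilde\lambda/\eta-p)\leq9\cdot\one_{\{|\lambda-\tilde\lambda|\leq8\eta\}}\leq C\int_s^{s+1}\exp(-e^{2\sigma}|\lambda-\tilde\lambda|^2)\dd\sigma .
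\]
Integrate this against $\mathrm d\bar\nu_\theta(\lambda)\dd\bar\nu_{\theta+t}(\tilde\lambda)\dd\theta$. By \eqref{eq:heat},
\[
\sum_p\int f_p(\theta)f_p(\theta+t)\dd\theta\leq C\big(\cI_s(t)-\cI_{s+1}(t)\big).
\]
The bound on the number of heavy indices completes the proof.
\end{proof}

In \eqref{eq:Ts}, we estimate the light indices by the Cauchy--Schwarz inequality, Lemma \ref{lem:light} and $\sum_p\|f_p\|_2^2\leq9$. For the heavy indices we use $g_p\leq f_p$ and Lemma \ref{lem:heavy}. This gives
\[
T_s\leq Cs^{-2}+C\big(\cI_s(t)-\cI_{s+1}(t)\big)+Cs^{5d+4}|t|\qquad\text{for all }t\in\R^d .
\]
Sum over $S\leq s<2S$, and average in $t$ at the scale $h_S=S^{-5d-6}$:
\[
\sum_{S\leq s<2S}T_s\leq\frac CS+C\langle\cI_S-\cI_{2S}\rangle_{h_S}.
\]
Now sum over the powers of two $S\geq S_0$ and apply Theorem \ref{thm:energy}. Since the sum in Theorem \ref{thm:flat} is monotone in $S_0$, this proves Theorem \ref{thm:flat}. \qed

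\end{document}
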